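\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The MST of an arbitrary graph]{Diameter of the minimal spanning tree of an arbitrary graph: a universal bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The minimal spanning tree (MST) of the complete graph with i.i.d.\ edge weights has diameter of order $n^{1/3}$. Comparable results have been available only for particular models whose critical percolation window is well understood. We ask how large the diameter can be on a graph about which nothing is known except its degrees.

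We show that for every connected simple graph, the expected diameter of the MST is at most a constant times $\sum_v\deg(v)^{-2/3}\log^6(2\deg(v))$. This is optimal apart from the logarithm. Together with a lower bound, it shows that the MST of every connected graph of minimum degree $n^{1-o(1)}$ has diameter $n^{1/3+o(1)}$, with no regularity or expansion assumption.

The same argument shows that if edges are present independently, with arbitrary probabilities at most $p\in[1/n,1/2]$, then the largest diameter of a component is $O(np^{2/3}\log^6(1/p))$ in expectation.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Give the edges of a finite connected graph i.i.d.\ continuous weights. The spanning tree of least total weight is the minimal spanning tree (MST). Its law does not depend on the weight distribution, and together with the uniform spanning tree it is one of the two standard models of a random spanning tree. This paper concerns its diameter, measured by counting edges.

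For the complete graph $K_n$, Addario-Berry, Broutin and Reed \cite{ABR} showed that the diameter is of order $n^{1/3}$, answering a question of Frieze and McDiarmid \cite{FM}. The scaling limit was constructed in \cite{ABGM}. The analysis has since been extended to random $3$-regular graphs \cite{ABS} and to rank-one inhomogeneous models \cite{Saf,BS}, where heavy tails can change the exponent. Each of these results starts from a detailed description of a single critical window for percolation on the underlying graph.

Other features of the MST are understood much more generally. Its total weight is known asymptotically for well-connected dense graph sequences \cite{HV}, and its local limit is known for all regular graphs of growing degree \cite{AS,NT}. For the uniform spanning tree, even the diameter is understood: Alon, Nachmias and Shalev \cite{ANS} proved that it is of order $n^{1/2}$ on every connected graph of minimum degree linear in $n$. This raises two questions for the MST.
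\begin{quote}
Is the diameter exponent $1/3$ on every connected graph of linear minimum degree? More generally, how large can the diameter be on a graph of minimum degree $\delta$?
\end{quote}
To our knowledge both have been open. We show that the answer to the first is yes, and that the answer to the second is $n\delta^{-2/3}$, up to a power of $\log\delta$. We have not been able to remove this logarithmic factor.

The difficulty is that percolation on a general graph has no single critical window. Different parts of the graph become critical at different times, many large clusters can coexist, and one cluster can keep growing through a succession of nearly critical regions. We therefore never locate a critical point. We prove instead that every graph has a limited supply of criticality: the susceptibility of the small clusters, integrated over the percolation parameter, is at most logarithmic per vertex. Each long stretch of an MST path is then charged to this supply.

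\subsection{Organization of the paper}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:res} states the results. Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:paths} we estimate the number of open paths in small clusters. In Section~\ref{sec:epoch} we use these estimates to control the growth of the MST while the percolation parameter is multiplied by four. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:disc} lists open questions.

\section{The model}\label{sec:model}

Throughout, $G=(V,E)$ is a finite simple graph with $n$ vertices and adjacency matrix $A$. Let $(U_e;\,e\in E)$ be i.i.d.\ uniform random variables on $[0,1]$.

\begin{defn}
Let $M=M(G)$ be the union, over the components of $G$, of their minimal spanning trees for the weights $(U_e)$. An edge $e$ is \emph{$t$-open} if $U_e\le t$. The components of the graph $G_t$ of $t$-open edges are the \emph{$t$-clusters}. For $R\subseteq V$, write $K_t(R)$ for the union of the $t$-clusters that meet $R$.
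\end{defn}

We refer to $t$ as time. The weights are almost surely distinct, so clusters join two at a time as $t$ increases.

\section{Main results}\label{sec:res}

All constants below are absolute.

\begin{thm}\label{thm:main}
If $G$ is connected and $n\ge2$, then
\[
\E[\diam(M)]\le C\sum_{v\in V}\frac{\log^6(2\deg(v))}{\deg(v)^{2/3}}\,.
\]
In particular, if $G$ has minimum degree at least $\delta\ge1$, then $\E[\diam(M)]\le Cn\delta^{-2/3}\log^6(2\delta)$.
\end{thm}

A \emph{chain of cliques} consists of disjoint complete graphs of orders $N_1,\dots,N_r\ge2$, with one edge between each consecutive pair. The two connecting edges at an intermediate clique are required to have different endpoints in it.

\begin{thm}\label{thm:lower}
\begin{enumerate}[\upshape(a)]
\item For every chain of cliques, $\E[\diam(M)]\ge c\sum_v\deg(v)^{-2/3}$.
\item If $G$ is connected with $n\ge2$ and average degree $\bar d$, then for all $x\ge1$,
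\[
\pr\big(\diam(M)<x^{-1}(\bar d^{\,2}/n)^{1/3}\big)\le Cx^{-2}.
\]
\end{enumerate}
\end{thm}

Taking cliques of orders between $\delta+1$ and $2\delta+1$ in part (a), and using Markov's inequality together with part (b), gives the following.

\begin{cor}
For integers $1\le\delta<n$, the maximum of $\E[\diam(M)]$ over connected graphs with $n$ vertices and minimum degree at least $\delta$ lies between
\[
c\,n\delta^{-2/3}\qquad\text{and}\qquad C\,n\delta^{-2/3}\log^6(2\delta).
\]
For any sequence of connected graphs of minimum degree $n^{1-o(1)}$, $\log\diam(M)/\log n\to1/3$ in probability.
\end{cor}

Our last result concerns percolation itself.

\begin{thm}\label{thm:perc}
Let $1/n\le p\le1/2$. Consider a random graph on $n$ vertices whose edges are present independently, with arbitrary probabilities $p_{xy}\le p$. Then
\[
\E\Big[\max_{\cC\text{ component}}\diam(\cC)\Big]\le C\,np^{2/3}\log^6(1/p).
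\]
\end{thm}

For $p=O(1/n)$ the bound is $O(n^{1/3}\log^6n)$, so up to logarithms no such model has longer components than the critical Erd\H{o}s--R\'enyi graph. Nachmias and Peres \cite{NP} proved an $O(n^{1/3})$ bound for percolation on graphs of maximum degree $d$ when $p\le(1+O(n^{-1/3}))/(d-1)$. Their hypothesis keeps every part of the graph from being supercritical. Theorem~\ref{thm:perc} has no such restriction.

\section{Definitions and preliminary results}\label{sec:prelim}

\subsection{Notation}
The letters $C,c$ denote positive absolute constants whose values may change. Paths are self-avoiding and oriented, and the length of a path is its number of edges. For $f:V\to\mathbb R$ and $R\subseteq V$, put $f(R)=\sum_{v\in R}f(v)$. Norms and inner products are those of $\ell^2(V)$.

The degrees enter only through
\[
W(t):=\sum_{v\in V}\big(1+t\deg(v)\big)^{-5/6}.
\]
This function is nonincreasing, and
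\begin{equation}\label{eq:W}
W(t)\le n,\qquad W(t/x)\le x^{5/6}W(t)\quad\text{for }x\ge1.
\end{equation}

\subsection{Some properties of MSTs and clusters}
By Kruskal's algorithm, the restriction of $M$ to a $t$-cluster is a spanning tree of that cluster consisting of $t$-open edges. Consequently,
\begin{equation}\label{eq:kruskal}
\text{a path in $M$ that meets a $t$-cluster meets it in a $t$-open subpath.}
\end{equation}

The set $K_t(R)$ does not depend on the weights of edges with both ends in $R$. In particular, for a fixed path $\gamma$, the process $(K_t(\gamma);\,t\ge0)$ is independent of the weights on $\gamma$. Define
\begin{equation}\label{eq:Pi}
\Pi_j(t,m):=t^j\sum_{\gamma\text{ of length }j}\pr\big(|K_t(\gamma)|\le m\big).
\end{equation}
Thus $\Pi_j(t,m)$ is the expected number of $t$-open paths of length $j$ in $t$-clusters with at most $m$ vertices.

\section{Paths in small clusters}\label{sec:paths}

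The following proposition holds for every finite graph, connected or not. Part (c) is the supply of criticality mentioned in Section~\ref{sec:intro}.

\begin{prop}\label{prop:paths}
Let $m\ge1$ be real, and let $t,\theta>0$.
\begin{enumerate}[\upshape(a)]
\item If $tm\le1$, then $\Pi_0(t,m)\le CW(t)$, and $\Pi_j(t,m)\le e^2n(1+tm)^j$ for all $j\ge0$.
\item If $tm^{3/2}\le1/6$, then $\Pi_j(t,m)\le CW(t)\exp\big(-j/(6\sqrt m)\big)$ for all $j\ge0$.
\item If $\theta m^{3/2}\le1/24$, then
\begin{align*}
\int_{\theta/8}^{4\theta}\sum_{j\ge0}\Pi_j(t,m)\,\frac{dt}t&\le CW(\theta)\log(2m),\\
\int_{\theta/8}^{4\theta}\sum_{j\ge0}j\,\Pi_j(t,m)\,\frac{dt}t&\le C\sqrt m\,W(\theta)\log(2m).
\end{align*}
\end{enumerate}
\end{prop}

Part (b) says that a cluster containing a long path must have large volume. For this principle in more homogeneous settings, see \cite{NP,AB}. The proof uses two lemmas.

\subsection{A fixed point equation}
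Fix $h\in(0,1]$ and consider
\begin{equation}\label{eq:fixed}
f=h+tA\big(1-e^{-f}\big),\qquad f:V\to[h,\infty).
\end{equation}
This is the survival equation for a multitype Poisson branching process, as in \cite{BJR}, with a ghost field $h$ in the sense of \cite{AiB}. Given a solution, put
\[
w=e^{-f/2},\qquad S(x,y)=t\,w(x)A(x,y)w(y).
\]

\begin{lem}\label{lem:fixed}
Equation \eqref{eq:fixed} has a $C^1$ family of solutions $(f_t;\,t\ge0)$, nondecreasing in $t$. The corresponding $w_t$ and $S_t$ satisfy
\begin{equation}\label{eq:gap}
\|S_t\|\le1-\sqrt h/3,\qquad\|w_t\|^2\le CW(t).
\end{equation}
Further, $\chi(t):=\langle w_t,(I-S_t)^{-1}w_t\rangle$ satisfies, for $0<t_1<t_2$,
\begin{equation}\label{eq:budget}
\int_{t_1}^{t_2}\chi(t)\,\frac{dt}t\le CW(t_1)\big(\log(2/h)+\log(t_2/t_1)\big).
\end{equation}
\end{lem}

\noindent{\bf Proof:}
Let $f$ be any solution. Put $B(x,y)=tA(x,y)e^{-f(y)}$ and $g=e^f-1>0$, so that $Bg=f-h$. For $z\ge h$,
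\[
\frac{z-h}{e^z-1}\le\frac{1-h/z}{1+z/2}\le1-\frac{\sqrt h}3\,,
\]
as one sees by treating $z\le\sqrt h$ and $z\ge\sqrt h$ separately. Hence $Bg\le(1-\sqrt h/3)g$, which bounds the spectral radius of the nonnegative matrix $B$. The symmetric matrix $S$ is conjugate to $B$ by $\mathrm{diag}(w)$. This proves the first bound in \eqref{eq:gap}.

In particular $I-B$ is invertible. Since every solution satisfies $h\le f\le h+t\deg$, the implicit function theorem continues the solution $f_0=h$ to all $t\ge0$. Differentiating \eqref{eq:fixed} gives
\begin{equation}\label{eq:deriv}
t\,\partial_tf=(I-B)^{-1}(f-h)=\sum_{j\ge1}B^jg\ \ge\ \sum_{j\ge1}B^jf\ \ge\ 0.
\end{equation}

Next, let $q(x)=t\sum_{y\sim x}e^{-f(y)}$, which equals $t\deg(x)-f(x)+h$ by \eqref{eq:fixed}. We have
\[
\sum_xe^{-f(x)}q(x)=\langle w,Sw\rangle\le\sum_xe^{-f(x)}.
\]
So at least half of $\sum_xe^{-f(x)}$ comes from vertices with $q(x)\le2$, and these have $f(x)\ge t\deg(x)-2$. Thus $\|w\|^2\le2e^2\sum_xe^{-t\deg(x)}\le CW(t)$.

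Finally, $e^{-f(x)}B^j(x,y)=w(x)S^j(x,y)w(y)$ is symmetric in $x$ and $y$. By \eqref{eq:deriv} and the inequality $z+1/z\ge2$,
\[
\sum_xe^{-f(x)}\frac{t\,\partial_tf(x)}{f(x)}\ \ge\ \sum_{j\ge1}\sum_{x,y}w(x)S^j(x,y)w(y)\frac{f(y)}{f(x)}\ \ge\ \chi(t)-\|w_t\|^2.
\]
The integral of the left side against $dt/t$ over $[t_1,t_2]$ is at most
\[
\sum_x\int_{f_{t_1}(x)}^\infty\frac{e^{-z}}z\,dz\le\|w_{t_1}\|^2\int_0^\infty\frac{e^{-z}}{z+h}\,dz\le\|w_{t_1}\|^2\big(1+\log(2/h)\big).
\]
Since $\|w_t\|\le\|w_{t_1}\|$ for $t\ge t_1$, \eqref{eq:budget} follows.
\qed

\subsection{An exploration process}
Percolation differs from the branching process because a vertex cannot be discovered twice. A small change of parameter absorbs this effect.

\begin{lem}\label{lem:explore}
Let $m\ge1$ and $0<t\le1/m$. Put $t^*=t/(1+tm)$, and let $f=f_{t^*}$ be the function of Lemma~\ref{lem:fixed} with $h=1/m$. Then for every $R\subseteq V$,
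\[
\pr\big(|K_t(R)|\le m\big)\le e^{2-f(R)}.
\]
\end{lem}

\noindent{\bf Proof:}
Write $K=K_t(R)$ and $u=1-e^{-f}$. Initially the vertices of $R$ are discovered. At each step, choose a discovered vertex $v$ that has not been chosen before. Reveal its $t$-open edges to undiscovered vertices, and declare the set $N_v$ of their other ends discovered. Let $D_v\subseteq K$ be the set discovered before this step. Conditionally on the past, $e^{-f(N_v)}$ has mean
\[
\prod_{y\sim v,\ y\notin D_v}\big(1-tu(y)\big)\le\exp\Big(-t\sum_{y\sim v,\ y\notin D_v}u(y)\Big).
\]
Therefore $\E[e^X]\le1$, where
\[
X=\sum_{v\in K}\Big(-f(N_v)+t\sum_{y\sim v,\ y\notin D_v}u(y)\Big).
\]
By \eqref{eq:fixed}, $tAu=(1+tm)(f-h)$. Hence on the event $\{|K|\le m\}$,
\begin{align*}
X&\ge f(R)-f(K)+(1+tm)\big(f(K)-h|K|\big)-tm\,u(K)\\
&\ge f(R)+tm\big(f(K)-u(K)\big)-2\ \ge\ f(R)-2.
\end{align*}
Markov's inequality completes the proof.
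\qed

\subsection{Proof of Proposition~\ref{prop:paths}}
Let $w$ and $S$ correspond to the parameters $t^*\in[t/2,t]$ and $h=1/m$, and put $\rho=1+tm=t/t^*$. Apply Lemma~\ref{lem:explore} to the vertex set of each path in \eqref{eq:Pi}, and bound the sum over paths by the sum over walks. This gives
\[
\Pi_j(t,m)\le e^2\rho^j\langle w,S^jw\rangle.
\]
Part (a) now follows from \eqref{eq:gap}, \eqref{eq:W} and $\|w\|^2\le n$.

If $tm^{3/2}\le1/6$, then $\rho\le1+1/(6\sqrt m)$. So $\rho\|S\|\le1-1/(6\sqrt m)$, which gives (b).

Under the same condition, every eigenvalue $\mu$ of $S$ satisfies $1-\mu\ge1/(3\sqrt m)$ and $1-\rho\mu\ge(1-\mu)/2$. Thus
\[
\sum_j(\rho\mu)^j\le\frac2{1-\mu}\,,\qquad\sum_jj(\rho\mu)^j\le\frac{12\sqrt m}{1-\mu}\,.
\]
By the spectral theorem, $\sum_j\Pi_j(t,m)\le C\chi(t^*)$ and $\sum_jj\Pi_j(t,m)\le C\sqrt m\,\chi(t^*)$. Since $dt/t\le2\,dt^*/t^*$, part (c) follows from \eqref{eq:budget} on $[\theta/16,4\theta]$.
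\qed

\section{Growth of the MST during one epoch}\label{sec:epoch}

Fix a small absolute constant $\theta_0>0$. For $0<\theta\le\theta_0$, define
\[
\Lambda=\log(1/\theta),\qquad s=s(\theta)=(24\theta)^{-2/3},\qquad\sigma=\sigma(\theta)=\frac s{8\Lambda}\,,\qquad W=W(\theta).
\]
For $\theta_0$ small we have $\Lambda\ge1$, $\sigma\ge1$ and $\sigma(\theta/4)\le s(\theta)$. All parts of Proposition~\ref{prop:paths} apply to sizes $1\le m\le s$ and times $t\le4\theta$.

Call a cluster \emph{large} if it has more than $\sigma$ vertices, and \emph{small} otherwise. Let
\[
D(\theta):=\max_{P\text{ path in }M}\#\big\{v\in P:\ |K_\theta(v)|>\sigma(\theta)\big\}.
\]

\begin{prop}\label{prop:epoch}
For every finite graph and every $\theta\le\theta_0$,
\[
\E[D(\theta)]\le\E[D(\theta/4)]+C\Lambda^6\theta^{2/3}W.
\]
\end{prop}

\subsection{The general strategy}
We follow the growth of $M$ along a geometric progression of times. This is the scanning method of {\L}uczak \cite{Luc}, applied to the MST in \cite{ABR} and to inhomogeneous graphs in \cite{BS}. In those works a single progression moves away from a known critical point. Here we use nested progressions of all mesh sizes, and pass to a finer one only where a path is growing quickly.

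We ignore logarithms in this outline. Section~\ref{sec:large} shows that about $\theta W$ large clusters are present during the epoch. In a time window of relative length $1/\ell$, a path gains about $\ell$ vertices next to each large cluster on it, unless it absorbs a small cluster containing a path of length $\ell$. Section~\ref{sec:long} shows that such a small cluster soon belongs to a cluster with about $1/(\ell\theta)$ new vertices. Proposition~\ref{prop:paths}(c) allows this to happen only about $\theta W$ times for each $\ell$. Summing over dyadic $\ell\le\theta^{-1/3}$ in Section~\ref{sec:scan} gives $\theta^{2/3}W$.

\subsection{The number of large clusters}\label{sec:large}
A \emph{birth} occurs when two small clusters join to form a large one. A \emph{merger} occurs when two large clusters join. Let $\beta=\beta(\theta)$ be the number of large clusters at time $\theta/8$ plus the number of births in $(\theta/8,4\theta]$. Then $\beta$ bounds the number of large clusters at any time in $[\theta/8,4\theta]$. It also bounds the number of mergers in $(\theta/8,4\theta]$.

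\begin{lem}\label{lem:beta}
We have $\E[\beta]\le C\Lambda^3\theta W$.
\end{lem}

\noindent{\bf Proof:}
Let $Y$ count the ordered pairs of vertices that, at some time in $[\theta/8,4\theta]$, lie in a common cluster with at most $s$ vertices. Suppose such a pair first becomes connected at a time $t>\theta/8$. Then it is joined by a path $\gamma$ whose largest weight is $t$ and which has $|K_t(\gamma)|\le s$. The largest weight on a path of length $j$ has density $jt^{j-1}$. So by Proposition~\ref{prop:paths}(b) and (c),
\[
\E[Y]\le\sum_j\Pi_j(\theta/8,s)+\int_{\theta/8}^{4\theta}\sum_jj\,\Pi_j(t,s)\,\frac{dt}t\le C\sqrt s\,\Lambda W.
\]

Consider the clusters formed at births, together with the large $(\theta/8)$-clusters having at most $s$ vertices. These sets are disjoint and have sizes in $(\sigma,s]$, so there are at most $Y/\sigma^2$ of them. The remaining large $(\theta/8)$-clusters have more than $s(\theta)\ge\sigma(\theta/4)$ vertices, so there are at most $\beta(\theta/4)$ of them. Thus
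\[
\E[\beta(\theta)]\le\E[\beta(\theta/4)]+C\Lambda^3\theta W(\theta).
\]
Now $\beta(\theta')=0$ once $\sigma(\theta')\ge n$, and $4^{-i}W(4^{-i}\theta)\le4^{-i/6}W(\theta)$ by \eqref{eq:W}. Iterating the last display proves the lemma.
\qed

\subsection{Clusters that absorb a long path}\label{sec:long}
Let $\ell$ be an integer with $20\Lambda\le\ell\le60\Lambda\sqrt s$, and let $a\in[\theta/8,2\theta]$. Put
\[
\eta=20\Lambda/\ell\le1,\qquad a'=(1+\eta)a\le4\theta.
\]
A \emph{witness} is an $a$-open path of length $\ell$ in a small $a$-cluster. Let $Z(a,\ell)$ be the number of $a'$-clusters that contain a witness.

\begin{lem}\label{lem:Z}
We have $\displaystyle\int_{\theta/8}^{2\theta}\E[Z(a,\ell)]\,\frac{da}a\le C\Lambda^4\theta W/\ell$.
\end{lem}

\noindent{\bf Proof:}
Fix $a$. Mark each vertex independently with probability $1-e^{-1/\sigma}$, independently of the weights. Let $H$ be the subgraph of $G$ induced by the vertices whose $a$-cluster contains no mark. The event $\{V(H)=R\}$ is determined by the marks and by the weights of edges with an end outside $R$. So, conditionally on $H$, the weights in $H$ are i.i.d.\ uniform.

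\smallskip
\emph{Step 1: The size of $H$.}
For $x\ge1$, apply Proposition~\ref{prop:paths}(a) at time $\min(a,1/x)$. By monotonicity and \eqref{eq:W}, we get $\Pi_0(a,x)\le C(1+\theta x)W$. Since $s/\sigma=8\Lambda$,
\begin{equation}\label{eq:tail}
\sum_v\pr\big(v\in H,\ |K_a(v)|>s\big)\le\int_s^\infty\frac{e^{-x/\sigma}}\sigma\,\Pi_0(a,x)\,dx\le C\theta^8W.
\end{equation}
Adding $\Pi_0(a,s)$ shows that $\E|V(H)|\le CW$.

\smallskip
\emph{Step 2: Witnesses grow inside $H$.}
In each $a'$-cluster counted by $Z(a,\ell)$, choose one witness by a rule depending only on the weights. Let $Z'$ be the number of chosen witnesses that lie in $H$. A small cluster is unmarked with probability at least $1/e$, so $\E[Z(a,\ell)]\le e\,\E[Z']$.

Put $m=\eta/(16\theta)$. Then $a'm\le\eta/4$, and $m\ge1$ because $\eta\ge1/(3\sqrt s)$. Let $Q_1$ count the $a$-open paths of length $\ell$ in $H$ whose $a'$-cluster in $H$ has at most $m$ vertices. Proposition~\ref{prop:paths}(a), applied to the graph $H$ at time $a'$, gives
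\[
\E[Q_1\mid H]\le e^2|V(H)|\Big(\frac{1+\eta/4}{1+\eta}\Big)^\ell\le e^2|V(H)|\,e^{-\eta\ell/4}.
\]
Hence $\E[Q_1]\le C\theta^5W$.

Put $\ell'=\lfloor1/\eta\rfloor$, so that $1/(2\eta)\le\ell'\le\ell/2$. Let $Q_2$ count the vertices at which an $a'$-open path in $H$ of length $\ell'$ starts. In a connected graph containing a path of length $\ell$, every vertex starts a path of length at least $\ell/2$. The chosen witnesses in $H$ lie in distinct $a'$-clusters of $H$. Therefore
\begin{equation}\label{eq:Zprime}
Z'\le Q_1+Q_2/m.
\end{equation}

\smallskip
\emph{Step 3: Bounding $Q_2$.}
Condition on $H$ and on its set of $a'$-open edges. A given $a'$-open path of length $\ell'$ is then $a$-open with probability $(1+\eta)^{-\ell'}\ge1/e$. So $\E[Q_2]$ is at most $e$ times the expected number of vertices $v\in H$ at which an $a$-open path of length $\ell'$ starts.

Put $m'=(\ell'/(30\Lambda))^2\le s$, and divide these vertices into three classes.
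\begin{enumerate}[\upshape(i)]
\item Those with $|K_a(v)|>s$ are covered by \eqref{eq:tail}.
\item Those with $|K_a(v)|\le m'$ exist only if $m'\ge1$. Their expected number is at most $\Pi_{\ell'}(a,m')\le C\theta^5W$, by Proposition~\ref{prop:paths}(b).
\item Those with $m'<|K_a(v)|\le s$ each start more than $m'$ open paths in a cluster of size at most $s$. Their expected number is at most $\sum_j\Pi_j(a,s)/m'$.
\end{enumerate}
Now $1/(mm')\le C\Lambda^2\eta\theta\le C\Lambda^3\theta/\ell$. So \eqref{eq:Zprime} gives
\[
\E[Z(a,\ell)]\le\frac{C\Lambda^3\theta}\ell\sum_j\Pi_j(a,s)+C\theta^5W.
\]
Integrate this using Proposition~\ref{prop:paths}(c). The last term is absorbed because $\ell\le C\Lambda\theta^{-1/3}$.
\qed

\subsection{Proof of Proposition~\ref{prop:epoch}}\label{sec:scan}
Let $\ell_0$ be the least power of two that is at least $20\Lambda$, and $\ell_1$ the least power of two that is at least $30\Lambda\sqrt s$. Let $X(t)$ count the $t$-open paths of length $\ell_1$ in $t$-clusters with at most $s$ vertices. By Proposition~\ref{prop:paths}(b),
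\begin{equation}\label{eq:X}
\E[X(t)]\le C\theta^5W\qquad\text{for }t\in[\theta/8,4\theta].
\end{equation}

Fix a path $P$ in $M$. All the bounds below are by random variables that do not depend on $P$. A vertex of $P$ with $|K_\theta(v)|>\sigma(\theta)$ is of one of three types:
\begin{enumerate}[\upshape(I)]
\item $|K_{\theta/4}(v)|>\sigma(\theta/4)$;
\item its $(\theta/4)$-cluster is large and has at most $s$ vertices;
\item its cluster becomes large during $(\theta/4,\theta]$.
\end{enumerate}
There are at most $D(\theta/4)$ vertices of type (I). By \eqref{eq:kruskal}, there are at most $\ell_1(\beta+X(\theta/4))$ of type (II), and this has mean at most $C\Lambda^4\theta^{2/3}W$. It remains to count the vertices of type (III).

\smallskip
\emph{Windows.}
Let $\xi$ be uniform on $[0,1]$ and independent of the weights. For a power of two $\ell\in[\ell_0,\ell_1]$, an \emph{$\ell$-window} is an interval $(a,b]$ with
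\[
\log a\in\xi+\tfrac1{16\ell}\mathbb Z,\qquad b=ae^{1/(16\ell)}.
\]
Each $\ell$-window with $\ell<\ell_1$ is the union of two $2\ell$-windows, which we call its halves. We keep only the $\ell_0$-windows meeting $(\theta/4,\theta]$ and the windows contained in them. These all lie in $[\theta/8,2\theta]$, and there are at most $C\ell$ of them for each $\ell$. Note that $b\le a(1+1/(8\ell))\le a'$. Averaging over $\xi$ and using Lemma~\ref{lem:Z},
\begin{equation}\label{eq:sumZ}
\E\Big[\sum_{\ell\text{-windows }(a,b]}Z(a,\ell)\Big]\le C\Lambda^4\theta W.
\end{equation}

\smallskip
\emph{Pieces.}
A \emph{piece} of a window $(a,b]$ is a maximal subpath of $P$ that lies in one large $b$-cluster and has all its vertices in small $a$-clusters. The pieces of a window are disjoint, and they are $b$-open by \eqref{eq:kruskal}. The same fact shows that
\begin{equation}\label{eq:pieces}
\text{a large $b$-cluster containing $r$ large $a$-clusters contains at most $r+1$ pieces.}
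\end{equation}
The vertices of a piece are partitioned by the pieces of the two halves that it contains.

Call a piece of an $\ell$-window $(a,b]$ \emph{long} if it contains an $a$-open path of length $\ell$. Start with all pieces of all $\ell_0$-windows. These cover the vertices of type (III). Successively for $\ell=\ell_0,2\ell_0,\dots,\ell_1/2$, replace each long piece of an $\ell$-window in the current collection by the pieces of the halves that it contains. Call the resulting pieces \emph{terminal}.

\smallskip
\emph{The number of terminal pieces.}
By \eqref{eq:pieces}, the $\ell_0$-windows have at most $C\ell_0\beta\le C\Lambda\beta$ pieces in total.

Consider a long piece of an $\ell$-window $(a,b]$. It lies in a large $a'$-cluster $\cC$ that is counted by $Z(a,\ell)$. Let $N(\cC)$ be the number of mergers inside $\cC$ during $(a,a']$. At every time in $[a,a']$, the set $\cC$ contains at most $1+N(\cC)$ large clusters. By \eqref{eq:pieces}, the two halves of $(a,b]$ together have at most $4(1+N(\cC))$ pieces in $\cC$.

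For fixed $\ell$, each time belongs to at most $C\Lambda$ of the intervals $(a,a']$. So the number of pieces of $2\ell$-windows produced by the procedure is at most
\[
4\sum_{\ell\text{-windows }(a,b]}Z(a,\ell)+C\Lambda\beta.
\]
By \eqref{eq:sumZ} and Lemma~\ref{lem:beta}, for each $\ell$ the number of terminal pieces of $\ell$-windows is therefore bounded by a random variable $T_\ell$ with
\begin{equation}\label{eq:T}
\E[T_\ell]\le C\Lambda^4\theta W.
\end{equation}

\smallskip
\emph{The length of terminal pieces.}
Let $k=\lceil4\Lambda\rceil$, so that $(k+1)\sigma\le s$. Call a path $\gamma$ \emph{exceptional} for the $\ell$-window $(a,b]$ if
\begin{itemize}
\item $\gamma$ is $b$-open and has length at most $k\ell$,
\item exactly $k$ of its edges are not $a$-open, and
\item $|K_a(\gamma)|\le s$.
\end{itemize}
Since $(b-a)/a\le1/(8\ell)$, the expected number of such paths, given $\xi$, is at most
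\[
\sum_{j\le k\ell}\binom jk(8\ell)^{-k}\,\Pi_j(a,s)\le CWk\ell\,(e/8)^k\le CWk\ell\,\theta^4.
\]
When $\ell=\ell_1$, we also call the paths counted by $X(a)$ exceptional. By \eqref{eq:X}, the same bound still holds.

Every subpath of length $k\ell$ of a terminal piece of an $\ell$-window contains an exceptional path. Indeed, suppose first that it contains an $a$-open path of length $\ell$. Then $\ell=\ell_1$, and that path is exceptional. Otherwise it has at least $k$ edges that are not $a$-open. Its initial segment ending with the $k$-th such edge meets at most $k+1$ $a$-clusters, all small, and so is exceptional.

A terminal piece that contains $r$ exceptional paths therefore has at most $k\ell(1+r)$ vertices. Summing over windows and over dyadic $\ell$, and using \eqref{eq:T}, we bound the number of vertices of type (III) by a random variable with mean at most
\[
C\sum_\ell k\ell\big(\Lambda^4\theta W+\ell\cdot Wk\ell\,\theta^4\big)\le C\Lambda^6\theta^{2/3}W.
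\]
Here we used $k\le C\Lambda$ and $\ell_1\le C\Lambda\theta^{-1/3}$. This proves the proposition.
\qed

\section{Proofs of the main results}\label{sec:proofs}

We have $D(\theta)=0$ once $\sigma(\theta)\ge n$. So Proposition~\ref{prop:epoch} gives, for $\theta\le\theta_0$,
\begin{equation}\label{eq:D}
\E[D(\theta)]\le C\sum_{i\ge0}(4^{-i}\theta)^{2/3}\log^6(4^i/\theta)\,W(4^{-i}\theta).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
A path in $M$ has at most $D(\theta_0)$ vertices in large $\theta_0$-clusters. By Proposition~\ref{prop:paths}(a), the expected number of vertices in small $\theta_0$-clusters is at most $CW(\theta_0)\le C\sum_v\deg(v)^{-5/6}$.

Put $\theta_i=4^{-i}\theta_0$. A vertex of degree $d\ge1$ contributes
\[
C\sum_{i\ge0}\theta_i^{2/3}\log^6(1/\theta_i)\,(1+\theta_id)^{-5/6}
\]
to the bound \eqref{eq:D} for $\E[D(\theta_0)]$. The terms with $\theta_i\le1/d$ are at most $\theta_i^{2/3}\log^6(1/\theta_i)$. The other terms are at most $\theta_i^{-1/6}d^{-5/6}\log^6(2d)$. Each group sums to at most $Cd^{-2/3}\log^6(2d)$, which proves the first assertion. The second follows because $d^{-2/3}\log^6(2d)\le C\delta^{-2/3}\log^6(2\delta)$ for $d\ge\delta$.
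\qed

\subsection{Proof of Theorem~\ref{thm:perc}}
The claim is trivial for $p>\theta_0$, so assume $p\le\theta_0$. Sample a graph $G$ by including each edge $xy$ independently with probability $p_{xy}/p$. Then $G_p$ has the required law. Condition on $G$ and take $\theta=p$.

Any two vertices of a $p$-cluster are joined by a $p$-open path in $M$. This path has at most $D(p)$ vertices if the cluster is large, and at most $\ell_1(1+X(p))$ vertices if it is small. By \eqref{eq:D}, \eqref{eq:X} and $W\le n$, the expected largest diameter is at most
\[
Cnp^{2/3}\log^6(1/p)+Cp^{-1/3}\log(1/p)\,(1+np^5).
\]
Since $np\ge1$, the first term dominates.
\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
(a) Equip $M(K_N)$ with the graph distance scaled by $N^{-1/3}$ and with the uniform measure. By \cite{ABGM}, this space converges in distribution, in the Gromov--Hausdorff--Prokhorov topology, to a compact measured real tree. By \cite{ABS}, the limiting measure is almost surely nonatomic. So the rescaled distance between two uniform vertices converges in distribution to a positive random variable. By symmetry and Fatou's lemma, any two distinct vertices of $K_N$ have expected distance at least $cN^{1/3}$ in $M(K_N)$.

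The MST of a chain of cliques consists of the connecting edges and the MSTs of the cliques. Hence $\E[\diam(M)]\ge c\sum_iN_i^{1/3}$. The $i$-th clique contributes at most $2N_i^{1/3}$ to $\sum_v\deg(v)^{-2/3}$, and (a) follows.

\smallskip
(b) Let $\lambda\ge\bar d$ be the largest eigenvalue of $A$. We work just above $1/\lambda$, which is the percolation threshold for dense graphs \cite{BBCR}. Let $\phi$ be a positive eigenvector for $\lambda$ with $\max\phi=1$. The eigenvalue equation at a maximizing vertex gives $\phi(V)\ge\lambda$.

Put $\eps=x(n/\lambda^2)^{1/3}$. After replacing $x$ by $4x$, it is enough to show that $\pr(\diam(M)<1/(4\eps))\le Cx^{-2}$. This is trivial if $\eps>1/4$, so assume $\eps\le1/4$, which forces $\lambda\ge8$. Put
\[
t=(1+3\eps)/\lambda,\qquad m=\eps/t\ge\eps\lambda/2\ge1.
\]
In Lemma~\ref{lem:explore} we then have $t^*=t/(1+\eps)\ge(1+\eps)/\lambda$.

We claim that $f\ge\eps\phi$. Suppose instead that $\kappa:=\min(f/\phi)<\eps$. Then \eqref{eq:fixed} gives $f\ge h+(1+\eps)(1-\eps/2)\kappa\phi>\kappa\phi$ at every vertex, a contradiction.

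Let $R$ contain each vertex independently with probability $q=x/(\eps\lambda)=(n\lambda)^{-1/3}$, independently of the weights. By Lemma~\ref{lem:explore},
\[
\pr\big(|K_t(R)|\le m\big)\le e^2\,\E\big[e^{-\eps\phi(R)}\big]\le e^{2-q\eps\phi(V)/2}\le e^{2-x/2}.
\]
On the other hand, the expected number of vertices within distance $1/\eps$ of $R$ in $G_t$ is at most
\[
q\sum_{0\le j\le1/\eps}t^j\langle\mathbf 1,A^j\mathbf 1\rangle\le\frac{Cqn}\eps\le Cx^{-2}m.
\]
So with probability at least $1-Cx^{-2}$, some vertex of $K_t(R)$ is at distance more than $1/\eps$ from $R$ in $G_t$. By \eqref{eq:kruskal}, $\diam(M)>1/\eps$ on this event.
\qed

\section{Discussion}\label{sec:disc}

We expect Theorem~\ref{thm:main} to hold without the logarithm. This would give diameter of order exactly $n^{1/3}$ for graphs of linear minimum degree, the full analogue of the theorem of \cite{ANS}. One factor of $\Lambda$ comes from \eqref{eq:budget}. The others arise because we rule out atypical clusters by counting their paths, and a single cluster can contain many paths.

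Theorem~\ref{thm:main} is a worst-case statement, and it can be far from the truth on well-connected graphs. For a random $3$-regular graph it gives a linear bound, whereas the diameter is of order $n^{1/3}$ \cite{ABS}. It would be interesting to have a bound for arbitrary graphs that also uses the spectrum and interpolates between the two behaviors. It is also natural to ask which scaling limits of $n^{-1/3}M$ can occur along sequences of dense graphs with several weakly connected parts.

\end{document}
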